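\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bw}{\mathbf w}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Growth of Sobolev norms for the cubic wave equation on $S^3$ through a particular basis and the Penrose transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

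\begin{document}
\maketitle

\begin{abstract}
We study the transfer of energy between frequencies for the defocusing conformal cubic wave equation on $S^3$. For every $s>\frac12$, $s\neq1$, there are smooth solutions whose $H^s$ norm goes from arbitrarily small to arbitrarily large values. For $\frac12<s<1$, generic solutions are global and unbounded in $H^s$. For $s$ slightly larger than $1$, generic solutions are unbounded once $u^3$ is multiplied by a generic, slowly increasing function of $|u|$.
\end{abstract}

\tableofcontents

\section{Introduction}

Our purpose is to construct solutions with growing Sobolev norms for the equation
\begin{equation}\label{nlw}
(\partial_T^2+1-\Delta_{S^3})u+u^3=0,\qquad u:\R\times S^3\to\R .
\end{equation}
We write $A=(1-\Delta_{S^3})^{1/2}$, $\vec u=(u,\partial_Tu)$ and $\HH^s=H^s\times H^{s-1}$, where $\|u\|_{H^s}=\|A^su\|_{L^2}$. The conserved energy is $\E(\vec u)=\frac12\|\vec u\|_{\HH^1}^2+\frac14\|u\|_{L^4}^4$, and the critical space is $\HH^{1/2}$.

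In \cite{dS}, following \cite{BT2}, A.-S. de Suzzoni solved \eqref{nlw} globally for rough random data. She expands the data in a well chosen basis of spherical harmonics, taken from \cite{BL}. This gives a wave which has infinite energy but good Lebesgue norms, and these norms suffice to bound the energy of the rest of the solution. The Penrose transform then carries the result to $\R^3$. We use the Penrose transform and, in one step, an energy bound of this kind to study another question. J.~Bourgain \cite{B00} asked whether a defocusing dispersive equation on a compact manifold can have solutions that are unbounded in $H^s$, $s>1$.

For the cubic Schr\"odinger equation on $\mathbb T^2$, growth by an arbitrary finite factor was proved in \cite{CKSTT}; see also \cite{GK}, and \cite{GHHMP} for $0<s<1$. Unbounded solutions have been constructed for equations with a modified Laplacian or a nonlocal nonlinearity \cite{B96,Ha}, for the Szeg\H o equation \cite{GG}, and on the non compact manifold $\R\times\mathbb T^2$ \cite{HPTV}. For wave equations, an energy transfer for large data is studied in \cite{Ku}. The resonant system of \eqref{nlw} was introduced in \cite{BCEHLM} as a model for turbulence in anti-de Sitter space; see also \cite{CEL,BHP}. The explicit solutions found there exchange only a bounded amount of energy, periodically in time. To our knowledge, neither arbitrarily large growth from small data nor an unbounded solution was known for \eqref{nlw}.

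\begin{theorem}\label{thA}
Let $s>\frac12$, $s\ne1$, and $\delta,K>0$. There are a smooth solution $u$ of \eqref{nlw} and a time $T>0$ such that
$$\|\vec u(0)\|_{\HH^s}\le\delta,\qquad \|\vec u(T)\|_{\HH^s}\geq K .$$
\end{theorem}

The value $s=1$ is excluded by the conservation of energy. Below this value the growth can be repeated indefinitely.

\begin{theorem}\label{thB}
Let $\frac12<s<1$. The data whose solution of \eqref{nlw} is global and satisfies
\begin{equation}\label{unb}
\limsup_{T\to+\infty}\|\vec u(T)\|_{\HH^s}=\infty
\end{equation}
form a residual subset of $\HH^s$. This set also has full measure for some centred Gaussian measure of full support on $\HH^s$, that is, for a Gaussian randomization along a suitable Hilbert basis.
\end{theorem}

Our last result concerns regularities above the energy. For $0<\eta\le1$, let $\mathcal G_\eta$ be the set of smooth even functions $g$ such that $g(0)=1$ and $0\le ug'(u)\le|u|^\eta$. It is a closed subset of $C^\infty(\R)$. The equation
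\begin{equation}\label{nlwg}
(\partial_T^2+1-\Delta_{S^3})u+g(u)u^3=0
\end{equation}
is local, autonomous, defocusing and energy subcritical, since $1\le g(u)\le1+|u|^\eta/\eta$.

\begin{theorem}\label{thC}
Let $0<\eta\le1$ and $1<s<1+\frac{\eta}{10}$. There is a residual set of $g\in\mathcal G_\eta$ such that, for a residual set of data in $\HH^s$, the solution of \eqref{nlwg} has $\vec u\in C(\R,\HH^s)$ and satisfies \eqref{unb}.
\end{theorem}

This answers Bourgain's question positively for a semilinear wave equation with the usual Laplacian and a local nonlinearity. We do not prove \eqref{unb} with $s>1$ for the pure power $g=1$, nor for smooth data, and we obtain no rate of growth.

The proofs start from the holomorphic monomials on $S^3\subset\C^2$. Their span is preserved by the resonant system \cite{CEL}. In this span we place a low frequency wave and a Gaussian beam of very high degree. They behave like two points of the hyperbolic plane which turn around each other, and after half a turn they have exchanged their energies. We then concentrate this solution by the dilations of $\R^{1+3}$, carried to the sphere by the Penrose transform. The concentrated wave is small in suitable Lebesgue norms, so that it can be added to any smooth solution, as in \cite{BT2,dS}.

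Two interacting bubbles were used to produce growth for other models in \cite{GLPR,ST}. Baire's theorem was used to pass from finite to infinite growth in \cite{Ha,GG}, and together with concentrating data in \cite{SuT}.

\paragraph{Plan of the paper} Section 2 proves the exchange of energy for the resonant equation. Section 3 returns to \eqref{nlw}, studies the dilations and proves Theorem \ref{thA}. Section 4 contains the proofs of Theorems \ref{thB} and \ref{thC}. The computations in the basis of monomials are in the appendix.

\section{Exchange of energy for the resonant equation}

This section is about the equation that governs small solutions of \eqref{nlw} made of holomorphic monomials. The link with \eqref{nlw} is established in Section 3.

\subsection{Choice of the basis and conserved quantities}

Let $\sigma$ be the uniform probability on $S^3=\{|z_1|^2+|z_2|^2=1\}$. Set $(f,g)=\int f\bar g\,d\sigma$, $\langle f,g\rangle=(Af,g)$ and $\|f\|^2=\langle f,f\rangle$. We have
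\begin{equation}\label{mono}
\int|z_1|^{2n}|z_2|^{2m}d\sigma=\frac{n!\,m!}{(n+m+1)!}.
\end{equation}
Hence the spherical harmonics
$$e_{n,m}=\binom{n+m}{n}^{1/2}z_1^nz_2^m,\qquad Ae_{n,m}=(n+m+1)e_{n,m},$$
are orthonormal for $\langle\cdot,\cdot\rangle$. Let $\DD$ be their closed span and $\Pi$ the orthogonal projection onto it. Let $f_m$ be the part of $f\in\DD$ of degree $m$ in $z_2$, and let $\DD_N$ be the subspace where $f_m=0$ unless $N$ divides $m$. For $|p|<1$ put
$$k_p=\frac{\sqrt{1-|p|^2}}{1-\bar pz_1}.$$

The first inequality below goes back to Carleman \cite{Ca} and Burbea \cite{Bu}. The next two lemmas are proved in the appendix.

\begin{lemma}\label{prod}
For $g,h\in\DD$ and $\alpha\ge0$,
$$\|A^{-\alpha}(gh)\|_{L^2}\le\|g\|\,\|A^{-\alpha}h\|,\qquad
\|A^{\alpha}(gh)\|_{L^2}\lesssim\|A^\alpha g\|\,\|h\|+\|g\|\,\|A^\alpha h\| .$$
If $g,h\in\DD_N$ and $g_0=0$, both bounds gain a factor $N^{-1/2}$. A function $L\in\DD$ of $z_1$ alone satisfies $\|L\|_{L^4}=\|L\|$ if and only if it is a multiple of some $k_p$.
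\end{lemma}

The resonant equation is
\begin{equation}\label{res}
i\partial_\tau f=A^{-1}\Pi(|f|^2f),\qquad\text{that is}\qquad i\langle\partial_\tau f,g\rangle=(f^2,fg)\quad\text{for all } g\in\DD .
\end{equation}
It preserves $\DD_N$, and it conserves $\|f\|$, $\|f\|_{L^4}$ and $\sum_m m\|f_m\|^2$. By Lemma \ref{prod}, its right-hand side $G(f)$ is a bounded cubic map on $\DD$, and $\|A^\alpha G(f)\|\lesssim\|f\|^2\|A^\alpha f\|$. Its solutions are therefore global, and they are smooth if their data are smooth.

Three more conserved quantities come from the conformal group. Let $K_-=\partial_{z_1}$ and $K_+=z_1A$, so that
$$K_+e_{n,m}=\sqrt{(n+1)(n+m+1)}\,e_{n+1,m},\qquad K_-=K_+^*\ \text{ for }\langle\cdot,\cdot\rangle.$$

\begin{definition}
Let $X=(X_0,X_1,X_2)$, where $X_0e_{n,m}=(2n+m+1)e_{n,m}$, $X_1=K_++K_-$ and $X_2=i(K_--K_+)$. The moment of $f$ is $M(f)=\langle Xf,f\rangle\in\R^3$.
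\end{definition}

On $\R^3$ we use the form $[a,b]=a_0b_0-a_1b_1-a_2b_2$, the cone $\mathcal C=\{a_0\ge\sqrt{a_1^2+a_2^2}\}$, and the product defined by $[a\wedge b,c]=\det(a,b,c)$. The unit hyperboloid is parametrized by
$$\bn(\zeta)=\frac{(1+|\zeta|^2,\,2\Re\zeta,\,2\Im\zeta)}{1-|\zeta|^2},\qquad|\zeta|<1 .$$
For two of its points we set
$$\varphi(a,b)=\frac8{(1+[a,b])^2},\qquad\Phi(a,b)=\varphi(a,b)\,a\wedge b .$$

\begin{lemma}\label{mom}
Let $f\in\DD$ be smooth.
\begin{enumerate}
\item[(i)] $M(f)=\sum_mM(f_m)\in\mathcal C$, and $M(k_p)=\bn(p)$.
\item[(ii)] $\Im(f^2,fXf)=0$. In particular \eqref{res} conserves $M$.
\item[(iii)] For $m\ge2$,
$$\int\frac{|f_m|^2}{|z_2|^2}\,d\sigma=\frac{\|f_m\|^2}{m},\qquad\int\bn(z_1)\frac{|f_m|^2}{|z_2|^2}\,d\sigma=\frac{M(f_m)}{m(m-1)} .$$
\item[(iv)] $4(1-|\zeta|^2)\Im\big(k_p(\zeta)\overline{Xk_p(\zeta)}\big)=-\Phi(\bn(p),\bn(\zeta))$.
\end{enumerate}
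\end{lemma}

\subsection{Motion of two waves}

Fix $p_0$ with $0<|p_0|<1$, and consider the system
\begin{equation}\label{ode}
\bp_*'=-\Phi(\bp_*,\bw_*),\quad \bw_*'=\Phi(\bp_*,\bw_*),\qquad \bp_*(0)=\bn(p_0),\quad\bw_*(0)=\bn(0).
\end{equation}
Both vectors stay on the unit hyperboloid. Their sum $\mathbf c$ is constant, hence so is $\varphi_*=\varphi(\bp_*,\bw_*)$. Each vector solves $y'=\varphi_*\,\mathbf c\wedge y$, which is a uniform rotation around the timelike axis $\mathbf c$. They have the same component along $\mathbf c$ and opposite components in $\mathbf c^\perp$. After half a turn, at some time $\theta_*>0$, we thus have
$$\bp_*(\theta_*)=\bn(0),\qquad\bw_*(\theta_*)=\bn(p_0).$$

For $N$ large, let $f$ be the solution of \eqref{res} with
$$f(0)=k_{p_0}+N^{-1/2}e_{0,N}\in\DD_N .$$
Write $f=L+P$, where $L=f_0$ depends on $z_1$ only.

\begin{proposition}\label{two}
As $N\to\infty$, at time $\tau=N(N-1)\theta$,
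$$M(L)\to\bp_*(\theta),\qquad M(P)\to\bw_*(\theta),$$
uniformly for $\theta\in[0,\theta_*]$. At all times, $1\le\|L\|^2\le1+\frac1N$ and $\|P\|^2\le\frac1N$.
\end{proposition}

In the proof, constants may depend on $p_0$, and $o(1)$ is uniform for $\theta\in[0,\theta_*]$. We begin by showing that the beam produces almost no harmonics. Let $Q_j=\|f_{jN}\|^2$. The conservation laws give $\sum_{j\geq0}Q_j=1+\frac1N$ and $\sum jQ_j=\frac1N$. Hence
\begin{equation}\label{kappa}
\kappa:=\|L\|^2-1=\sum_{j\ge2}(j-1)Q_j\in\Big[0,\frac1N\Big],\qquad\|P\|^2\le\frac1N .
\end{equation}

\begin{lemma}\label{nf}
Let $D(L)=\|L\|^4-\|L\|_{L^4}^4$. For $0\le\tau\le\theta_*N^2$ we have $\kappa+D(L)\lesssim N^{-3/2}$.
\end{lemma}

\begin{proof}
The functions $L^2$ and $2LP+P^2$ are orthogonal, and $\|2LP+P^2\|_{L^2}\lesssim N^{-1}$ by Lemma \ref{prod}. Since $\|f\|_{L^4}^4$ is conserved and is at least $1$, we get
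\begin{equation}\label{deficit}
0\le D(L)\lesssim\kappa+N^{-2}.
\end{equation}
Testing \eqref{res} against a function $g$ of $z_1$ gives
\begin{equation}\label{eqL}
i\langle\partial_\tau L,g\rangle=(L^2,Lg)+(2LP+P^2,Pg).
\end{equation}
The last term is $O(N^{-2}\|g\|)$.

The function $D$ is nonnegative and its Hessian is bounded on bounded sets, so $\|\nabla D(L)\|^2\lesssim D(L)$. Moreover $\nabla D(L)=4(\|L\|^2L-A^{-1}\Pi(|L|^2L))$. With \eqref{deficit} this gives
$$\|\partial_\tau L+iL\|\lesssim\sqrt\kappa+N^{-1}.$$
If $g\in\DD_N$ and $g_0=0$, then $(f^2,fg)=(2LP+P^2,fg)$. Hence $\|\partial_\tau P\|\lesssim N^{-3/2}$.

Let $\Gamma=(P^2,LP)$. By \eqref{eqL}, $\partial_\tau\kappa=2\Im\Gamma$. The function $P^2$ has degree at least $2N$ in $z_2$, and $\|P-f_N\|^2\le\kappa$. So for every function $g$ of $z_1$,
$$|(P^2,gP)|=|(P^2,g(P-f_N))|\le N^{-2}\sqrt\kappa\,\|g\| .$$
It follows that $|\Gamma|\lesssim N^{-5/2}$ and that
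$$\partial_\tau\Gamma=i\Gamma+O\big(N^{-2}\sqrt\kappa(\sqrt\kappa+N^{-1})\big)+O\big(N^{-1}\|P\|^2\|\partial_\tau P\|\big).$$
Therefore $|\partial_\tau(\kappa+2\Re\Gamma)|\lesssim N^{-2}\kappa+N^{-7/2}$. Gronwall's lemma gives $\kappa\lesssim N^{-3/2}$, and \eqref{deficit} then bounds $D(L)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
Set $a=M(L)$ and $b=M(P)$. These vectors lie in $\mathcal C$ and their sum is constant, so they are bounded. A prime denotes $d/d\theta$.

\emph{Step 1: description of the two waves.} Since $a_0$ is bounded, $L$ stays in a compact subset of $\DD$ independent of $N$. By Lemma \ref{nf} and the case of equality in Lemma \ref{prod}, we can write $L=e^{i\alpha}k_p+r$, where $\|r\|=o(1)$ and $p$ stays in a compact subset of the disc. With $\bp=\bn(p)$ and $\rho_0=M(r)$, this gives
\begin{equation}\label{desca}
a=\bp+\rho_0+o(1),\qquad\rho_0\in\mathcal C .
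\end{equation}

Let $\nu$ be the image of the measure $N(N-1)|P|^2|z_2|^{-2}d\sigma$ under $z\mapsto\bw=\bn(z_1)$. The $f_{jN}$ are orthogonal for any weight depending only on $z_1$. By Lemma \ref{mom}(iii), the mass of $\nu$ is $(N-1)\sum_{j\ge1}Q_j/j$, which is $1+o(1)$ by \eqref{kappa} and Lemma \ref{nf}. By the same formulas,
\begin{equation}\label{descb}
b=\int\bw\,d\nu+\rho_1,\qquad\rho_1=\sum_{j\geq2}\Big(1-\frac{N-1}{j(jN-1)}\Big)M(f_{jN})\in\mathcal C .
\end{equation}
In particular $\int\bw_0\,d\nu\lesssim1$.

\emph{Step 2: the force between them.} By \eqref{eqL} and Lemma \ref{mom}(ii),
$$\partial_\tau a=4\int\Im(L\,\overline{XL})\,|P|^2d\sigma+2\Im\int|P|^2P\,\overline{XL}\,d\sigma .$$
For a function $g$ of $z_1$, the Cauchy--Schwarz inequality gives $|g|\le\|g\|\,|z_2|^{-1}$ and $|Xg|\lesssim\|g\|\,|z_2|^{-3}$ on $S^3$. Replacing $L$ by $e^{i\alpha}k_p$ in the first integral therefore costs $O(N^{-2}\|r\|\int\bw_0\,d\nu)=o(N^{-2})$.

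The second integral is at most $C\|z_2^{-2}P\|_{L^2}\|z_2^{-1}P^2\|_{L^2}$. The first factor is $O(N^{-1})$, by the definition of $\nu$. For the other one, \eqref{mono} and Lemma \ref{prod} give
$$\|z_2^{-1}P^2\|_{L^2}^2\le N^{-1}\|A^{1/2}(P^2)\|_{L^2}^2\lesssim N^{-2}\,b_0\,\|P\|^2\lesssim N^{-3}.$$
So the second integral is $O(N^{-5/2})$. By Lemma \ref{mom}(iv),
\begin{equation}\label{force}
b'=-a'=\int\Phi(\bp,\bw)\,d\nu(\bw)+o(1).
\end{equation}

\emph{Step 3: comparison with \eqref{ode}.} Let $Y=[a,\bp_*]+[b,\bw_*]-2$, so that $Y(0)=1/N$. Put $d=|\bp-\bp_*|$ and $\ell=|\bw-\bw_*|$. The vectors $\bp,\bp_*,\bw_*$ stay in a compact part of the hyperboloid. Hence
$$[\bp,\bp_*]-1\gtrsim d^2,\qquad[\bw,\bw_*]-1\gtrsim\min(\ell,\ell^2),$$
and $[\rho,\bp_*],[\rho,\bw_*]\gtrsim|\rho|$ for $\rho\in\mathcal C$. By \eqref{desca} and \eqref{descb},
\begin{equation}\label{coer}
W:=d^2+\int\min(\ell,\ell^2)\,d\nu+|\rho_0|+|\rho_1|\le CY+o(1).
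\end{equation}
Write $\varphi=\varphi(\bp,\bw)$. Using \eqref{ode}, \eqref{force} and the antisymmetry of the determinant,
\begin{align*}
[a,\bp_*]'&=-\int\det(\bp-\bp_*,\ \varphi\bw-\varphi_*\bw_*,\ \bp_*)\,d\nu+O(|\rho_0|)+o(1),\\
[b,\bw_*]'&=\int\det(\varphi\bp-\varphi_*\bp_*,\ \bw-\bw_*,\ \bw_*)\,d\nu+O(|\rho_1|)+o(1).
\end{align*}
The functions $\varphi\bw$ and $\varphi\bp$ are bounded and Lipschitz in $(\bp,\bw)$, because $[\bp,\bw]\gtrsim|\bw|$. So both integrands are at most
$$C(d+\ell)\min(1,d+\ell)\lesssim d^2+\min(\ell,\ell^2).$$
Hence $Y'\le CW+o(1)\le CY+o(1)$. By Gronwall's lemma and \eqref{coer}, $W=o(1)$. The result now follows from \eqref{desca} and \eqref{descb}.
\end{proof}

\subsection{Growth of the Sobolev norms}

\begin{proposition}\label{resgrowth}
Let $s>\frac12$, $s\ne1$ and $K>0$. There are a smooth solution $f\neq0$ of \eqref{res} and $\tau_*>0$ such that $\|f(\tau_*)\|_{H^s}\ge K\|f(0)\|_{H^s}$.
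\end{proposition}

\begin{proof}
Take $f$ as in Proposition \ref{two} and $\tau_*=N(N-1)\theta_*$. For $g\in\DD$ we have $\frac12M_0(g)\le\|g\|_{H^1}^2\le M_0(g)$.

If $s>1$, then $\|f(0)\|_{H^s}^2=(1+o(1))N^{2s-2}$. At time $\tau_*$, H\"older's inequality gives
$$\|f\|_{H^s}^2\ge\|P\|_{H^s}^2\ge\frac{\|P\|_{H^1}^{2(2s-1)}}{\|P\|^{2(2s-2)}}\ge\Big(\frac{\bn_0(p_0)}2+o(1)\Big)^{2s-1}N^{2s-2}.$$
Choose $|p_0|$ close to $1$, and then $N$ large.

If $s<1$, then at time $\tau_*$
$$\|f\|_{H^s}^2\le\|L\|^{4-4s}M_0(L)^{2s-1}+\|P\|^{4-4s}M_0(P)^{2s-1}=1+o(1).$$
On the other hand $\|f(0)\|_{H^s}\ge\|k_{p_0}\|_{H^s}$, which tends to infinity as $|p_0|\to1$. The reversed solution $\overline{f(\tau_*-\tau,\bar z)}$ has the required property.
\end{proof}

\section{Penrose transform and concentrated solutions}

We first turn the solutions of Section 2 into small solutions of \eqref{nlw}. We then use an exact symmetry of \eqref{nlw} to move them to high frequencies. Recall that smooth data give global smooth solutions of \eqref{nlw}.

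\subsection{Back to the wave equation}

For a complex function $y$ let $\mathcal Ry=(y+\bar y,\,-iAy+iA\bar y)$. Then $\|\mathcal Ry\|_{\HH^s}=2\|y\|_{H^s}$.

\begin{lemma}\label{aver}
Let $f$ be a smooth solution of \eqref{res}, and let $u^\eps$ solve \eqref{nlw} with data $\eps\mathcal Rf(0)$. For every $k$ and $\tau_*$, as $\eps\to0$,
$$\sup_{0\le\frac32\eps^2T\le\tau_*}\Big\|\vec u^{\,\eps}(T)-\eps\,\mathcal R\,e^{-iTA}f\big(\tfrac32\eps^2T\big)\Big\|_{\HH^k}\lesssim\eps^3 .$$
\end{lemma}

\begin{proof}
Take $k\ge2$ and write $\vec u^{\,\eps}=\eps\mathcal Re^{-iTA}y$. Then $\partial_Ty=\eps^2G(T,y)$, where
$$G(T,y)=-\tfrac i2A^{-1}e^{iTA}\big(e^{-iTA}y+\overline{e^{-iTA}y}\big)^3 .$$
This is a bounded cubic map on $H^k$, continuous and $2\pi$-periodic in $T$. Let $G_0$ be its mean in $T$.

Suppose that $y\in\DD$, so that $e^{-iTA}y(z)=e^{-iT}y(e^{-iT}z)$. On harmonic polynomials of bidegree $(p,q)$ in $(z,\bar z)$, the operator $A$ equals $p+q+1$. The $(p,q)$ component of $y^j\bar y^{3-j}$ thus appears in $G$ with the factor $e^{i(2q+4-2j)T}$. Its mean vanishes unless $(j,q)=(2,0)$ or $(3,1)$. The second case does not occur, because $y^3$ is holomorphic. Hence $G_0(y)=-\frac{3i}2A^{-1}\Pi(|y|^2y)$.

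Let $B(T,y)=\int_0^T(G(T',y)-G_0(y))\,dT'$, which is periodic in $T$. The function $\tilde y=f+\eps^2B(T,f)$, with $f$ evaluated at $\frac32\eps^2T$, satisfies $\partial_T\tilde y=\eps^2G(T,\tilde y)+O(\eps^4)$ and $\tilde y(0)=y(0)$. Gronwall's lemma gives $\|y-\tilde y\|_{H^k}\lesssim\eps^2$.
\end{proof}

\subsection{Properties of the dilations}

Let $(R,\omega)$ be polar coordinates around a pole $x\in S^3$. The Penrose transform is given by $T\pm R=2\arctan(t\pm r)$. We read the dilation $(t,r)\mapsto(\Lambda t,\Lambda r)$, with $\Lambda=e^\lambda\ge1$, in these variables.

\begin{definition}
Let $h$ be the continuous extension to $\R$ of $\alpha\mapsto2\arctan(\Lambda\tan\frac\alpha2)$, $|\alpha|<\pi$, such that $h(\alpha+2\pi)=h(\alpha)+2\pi$. Define $\Theta(T,R,\omega)=(T',R',\omega)$ and $J$ by
$$T'\pm R'=h(T\pm R),\qquad J=\sqrt{h'(T+R)\,h'(T-R)} .$$
\end{definition}

We have
\begin{equation}\label{hprime}
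h'(\alpha)=\frac{\Lambda}{\cos^2\frac\alpha2+\Lambda^2\sin^2\frac\alpha2}=\cosh\lambda+\sinh\lambda\,\cos h(\alpha).
\end{equation}
Moreover $\sin T'=J\sin T$, $\sin R'=J\sin R$ and
$$\cos T'=J(\cosh\lambda\cos T-\sinh\lambda\cos R),\qquad\cos R'=J(\cosh\lambda\cos R-\sinh\lambda\cos T).$$
So $\Theta$ is a smooth conformal diffeomorphism of $\R\times S^3$ with conformal factor $J$. By conformal covariance,
$$(\partial_T^2+A^2)(J\,u\circ\Theta)=J^3\,\big((\partial_T^2+A^2)u\big)\circ\Theta .$$
Thus $u\mapsto J\,u\circ\Theta$ preserves \eqref{nlw}, as well as the linear equation. Each slice $T\in2\pi\Z$ is fixed by $\Theta$, and the Cauchy data on it are transformed by
$$D_\Lambda(\phi_0,\phi_1)=(j\,\phi_0\circ\Theta_0,\ j^2\phi_1\circ\Theta_0),\qquad j=h'(R),\quad\Theta_0(R,\omega)=(h(R),\omega).$$

\begin{lemma}\label{dil}
For $s\ge\frac12$ there is $C_s$ such that, for all $\Lambda\geq1$ and all poles,
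$$\|D_\Lambda\phi\|_{\HH^s}\le C_s\Lambda^{s-1/2}\|\phi\|_{\HH^s}.$$
For every $\phi\in\HH^s$ and $\Lambda\geq 1$, there is a pole such that
$$\|D_\Lambda\phi\|_{\HH^s}\ge C_s^{-1}\Lambda^{s-1/2}\|\phi\|_{\HH^s}.$$
\end{lemma}

\begin{proof}
The Jacobian of $\Theta_0$ is $j^3$, so $D_\Lambda$ preserves the form $\varpi(\phi,\psi)=\int(\phi_1\psi_0-\phi_0\psi_1)d\sigma$. The kernel of $A^{-1}$ is $|y-y'|^{-2}$, and $|\Theta_0y-\Theta_0y'|^2=j(y)j(y')|y-y'|^2$. Hence $D_\Lambda$ is an isometry on the second factor of $\HH^{1/2}$. By duality it is an isometry of $\HH^{1/2}$.

By \eqref{hprime},
$$\partial_T(J\,u\circ\Theta)=J\,\big((\cosh\lambda\,\partial_T+\sinh\lambda\,Z)u\big)\circ\Theta,$$
where $Z=\cos T\cos R\,\partial_T-\sin T\sin R\,\partial_R-\sin T\cos R$. Apply this to solutions of the linear equation and take the data at $T=0$. We get
\begin{equation}\label{comm}
\mathcal AD_\Lambda=D_\Lambda(\cosh\lambda\,\mathcal A+\sinh\lambda\,\mathcal Z),
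\end{equation}
where
$$\mathcal A\phi=(\phi_1,-A^2\phi_0),\qquad\mathcal Z\phi=\big(\cos R\,\phi_1,\,-\cos R\,(A^2+1)\phi_0-\sin R\,\partial_R\phi_0\big).$$
Both operators map $\HH^{s+1}$ to $\HH^s$, and $\mathcal A$ does so isometrically. Iterating \eqref{comm} proves the upper bound for $s\in\frac12+\N$. The general case follows by interpolation.

For the lower bound, let $q_s(\phi)$ be the mean of $\|D_\Lambda\phi\|_{\HH^s}^2$ over the pole. This quadratic form is invariant under $SO(4)$ and does not couple $\phi_0$ with $\phi_1$. By Schur's lemma, it is enough to bound it from below when $\phi$ is an eigenfunction of $A$, say with eigenvalue $n$ and $\|\phi\|_{\HH^{1/2}}=1$.

We have $\|\phi\|_{\HH^1}^2=\varpi(\phi,\mathcal A\phi)$, and $\mathcal Z$ is odd with respect to the pole. So \eqref{comm} gives $q_1(\phi)=n\cosh\lambda\ge n\Lambda/2$. We also know that $q_{1/2}(\phi)=1$ and $q_{3/2}(\phi)\lesssim(n\Lambda)^2$. Since $\log q_s(\phi)$ is convex in $s$, it follows that $q_s(\phi)\gtrsim(n\Lambda)^{2s-1}$ for all $s\ge\frac12$.
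\end{proof}

\begin{lemma}\label{Jbound}
Let $I$ be an interval of length $2\pi$, and let $2\le\varrho\le3$. Then
$$\|J\|_{L^2(I,L^6)}+\|J\|_{L^4(I\times S^3)}\lesssim1,$$
$$\|J^{5/2}\|_{L^{4/3}(I\times S^3)}\lesssim\Lambda^{-1/2},\qquad\|J\|_{L^\infty(I,L^\varrho)}\lesssim\Lambda^{1-3/\varrho}.$$
\end{lemma}

\begin{proof}
The function $J$ is invariant under $(T,R)\mapsto(T+\pi,\pi-R)$, so we may assume $|T|\le\frac\pi2$. By \eqref{hprime},
$$J\lesssim\Lambda\big(1+\Lambda\big|R-|T|\big|\big)^{-1}\big(1+\Lambda(R+|T|)\big)^{-1}.$$
Let $t=|T|+\Lambda^{-1}$. Integrating against $R^2dR$, separately over $R\le2t$ and $R\ge2t$, we find $\|J(T)\|_{L^\varrho}^\varrho\lesssim\Lambda^{-1}t^{2-\varrho}$ for every finite $\varrho\ge2$. The four bounds follow.
\end{proof}

\subsection{Solutions with a large growth}

\begin{proposition}\label{bubble}
Let $s>\frac12$, $s\neq1$ and $K>0$. There is a smooth $\phi$ and, for every $\Lambda\ge1$, a pole such that
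$$\|D_\Lambda\phi\|_{\HH^s}\le\Lambda^{s-1/2},$$
and such that the following holds. For small $\eps$, let $w$ be the solution of \eqref{nlw} with data $\eps D_\Lambda\phi$. There is a time $T_\eps\in2\pi\N$, comparable to $\eps^{-2}$, such that:
\begin{enumerate}
\item[(i)] $|w|\lesssim\eps J$ on $[0,T_\eps]\times S^3$, uniformly in $\eps$ and $\Lambda$.
\item[(ii)] Suppose that $\eps\to0$ and $\Lambda\to\infty$. Let $\xi$ be a sum of finitely many terms, each of which is $o(\eps\Lambda^{s'-1/2})$ in $\HH^{s'}$ for some fixed $s'$ depending on the term. Then
$$\|\vec w(T_\eps)+\xi\|_{\HH^s}\ge(K-o(1))\,\eps\Lambda^{s-1/2}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Take $f,\tau_*$ from Proposition \ref{resgrowth}, with $K$ replaced by $C_s^2K$. Put $\phi=\mathcal Rf(0)$ and $\psi=\mathcal Rf(\tau_*)$. Using the scaling $f\mapsto cf(c^2\tau)$, we may assume that $\|\phi\|_{\HH^s}=C_s^{-1}$. By Lemma \ref{dil}, we can choose the pole so that $\|D_\Lambda\psi\|_{\HH^s}\ge K\Lambda^{s-1/2}$.

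Let $T_\eps$ be the largest multiple of $2\pi$ such that $\frac32\eps^2T_\eps\le\tau_*$. We have $w=J\,u^\eps\circ\Theta$, and $\Theta$ preserves $[0,T_\eps]\times S^3$. So Lemma \ref{aver} gives (i). It also gives $\vec w(T_\eps)=\eps D_\Lambda\psi_\eps$, with $\psi_\eps\to\psi$ in $C^\infty$.

Let $\Pi_B$ be the spectral projection on $\{\Lambda/B\le A\le B\Lambda\}$. Lemma \ref{dil}, with the exponents $\frac12$ and $s+1$, gives
$$\|(1-\Pi_B)D_\Lambda\psi\|_{\HH^s}\lesssim\Lambda^{s-1/2}(B^{1/2-s}+B^{-1}).$$
For fixed $B$, both $\Pi_B\xi$ and $\eps D_\Lambda(\psi_\eps-\psi)$ are $o(\eps\Lambda^{s-1/2})$ in $\HH^s$. Since $B$ is arbitrary, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Apply Proposition \ref{bubble} with $2K/\delta$ in place of $K$. Take $\eps=\delta\Lambda^{1/2-s}$, $\xi=0$ and $\Lambda$ large.
\end{proof}

\section{Unbounded solutions}

We now add the solution of Proposition \ref{bubble} to an arbitrary smooth solution and show that its growth survives.

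We use the Strichartz estimates on $S^3$ \cite{Ka}. Let $(\partial_T^2+A^2)u=F$ on an interval $I=[T_0,T_1]$ of length at most $2\pi$. If $\frac1q+\frac3\varrho=\frac12$ and $6\le\varrho<\infty$, then
\begin{align}
\|u\|_{L^q(I,L^\varrho)}&\lesssim\|\vec u(T_0)\|_{\HH^1}+\|F\|_{L^1(I,L^2)},\label{S1}\\
\|u\|_{L^4(I\times S^3)}&\lesssim\|\vec u(T_0)\|_{\HH^{1/2}}+\|F\|_{L^{4/3}(I\times S^3)},\label{S2}\\
\|\vec u(T_1)\|_{\HH^{1/2}}&\le\|\vec u(T_0)\|_{\HH^{1/2}}+C\|F\|_{L^{4/3}(I\times S^3)}.\label{S3}
\end{align}
They imply in the usual way that \eqref{nlw} is locally well-posed in $\HH^s$ for $s>\frac12$; see for instance \cite{BT1}. In particular, the data whose solution exists on a given compact interval form an open set, on which the solution depends continuously on the data.

\subsection{Unbounded solutions: case 1, below the energy}

Here $\frac12<s<1$. The added wave has a very large energy but small Lebesgue norms, which is the situation of \cite{dS}.

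\begin{proposition}\label{add}
Let $\delta,K,E>0$ and $m\ge1$. There are a smooth $\zeta$ with $\|\zeta\|_{\HH^s}\le\delta$ and a time $\bar T$ with the following property. If $v_0$ is a smooth datum with $\E(v_0)\le E$, and if $\frac1m\le|\alpha|\le m$, then the solution of \eqref{nlw} with data $v_0+\alpha\zeta$ satisfies $\sup_{[0,\bar T]}\|\vec u\|_{\HH^s}>K$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{bubble} with $2mK/\delta$ in place of $K$, and set $\zeta=\delta\Lambda^{1/2-s}D_\Lambda\phi$. Changing $u$ into $-u$, we may assume $\alpha>0$. Put $\eps=\alpha\delta\Lambda^{1/2-s}$, and let $w$ be the corresponding solution. All the bounds below are uniform in $\alpha$ and $v_0$.

The difference $v=u-w$ has data $v_0$ and solves
$$(\partial_T^2+A^2)v+v^3=-3v^2w-3vw^2 .$$
Let $\mathcal F=(1+\E(\vec v))^{1/2}$. Since $H^1\subset L^6$,
\begin{equation}\label{gron}
\partial_T\mathcal F\lesssim\|w\|_{L^6}^2\,\mathcal F+\|v^2w\|_{L^2}.
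\end{equation}
By Lemma \ref{Jbound}, $\int_0^{T_\eps}\|w\|_{L^6}^2\,dT\lesssim\eps^2T_\eps\lesssim1$.

Suppose that $\mathcal F\le B$ on $[0,T']\subset[0,T_\eps]$, and fix $\varrho>12/(1-s)$. We have $|v^2w|\le|v|^3+|v|w^2$. So \eqref{S1} bounds $\|v\|_{L^2(I,L^\varrho)}$ by a constant $C(B)$ on every interval $I\subset[0,T']$ of length at most $2\pi$. By H\"older's inequality and the last bound of Lemma \ref{Jbound},
$$\int_0^{T'}\|v^2w\|_{L^2}\,dT\le C(B)\,T_\eps\,\eps\Lambda^{-1/2+6/\varrho}\le C(B)\,\Lambda^{s-1+6/\varrho}.$$
This tends to $0$ as $\Lambda\to\infty$. Gronwall's lemma applied to \eqref{gron} gives $\mathcal F\le C_1(\sqrt{1+E}+o(1))$ on $[0,T']$, with $C_1$ independent of $B$. Taking $B=2C_1\sqrt{1+E}$, a continuity argument shows that $\mathcal F\le B$ on $[0,T_\eps]$ for large $\Lambda$.

Since $\eps\Lambda^{1/2}\to\infty$, we can take $\xi=\vec v(T_\eps)$ and $s'=1$ in Proposition \ref{bubble}(ii). We obtain $\|\vec u(T_\eps)\|_{\HH^s}\ge2K-o(1)$.
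\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Let $O_k$ be the set of data whose solution exists on $[-k,k]$ and has an $\HH^s$ norm larger than $k$ at some positive time of existence. It is open by the local theory. It is dense by Proposition \ref{add}, since smooth solutions are global. For data in $\bigcap_kO_k$ the solution is global and unbounded for positive times. It is bounded on compact intervals, so \eqref{unb} holds.

To build the Gaussian measure, fix a Hilbert basis $(\beta_j)_{j\geq1}$ of $\HH^s$ made of smooth data. We choose by induction smooth $\zeta_j$ and radii $1=r_0\ge r_1\ge\dots>0$ such that $\|\zeta_j\|_{\HH^s}\le4^{-j}r_{j-1}$. For odd $j$, we take for $\zeta_j$ a small nonzero multiple of $\beta_{(j+1)/2}$, and $r_j=r_{j-1}$. For even $j$, Proposition \ref{add} provides $\zeta_j$ such that the compact set
$$\Big\{\sum_{i\le j}\alpha_i\zeta_i\ :\ |\alpha_i|\le2^j\text{ for all }i\le j,\quad|\alpha_j|\ge2^{-j}\Big\}$$
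lies in $O_j$. We then choose $r_j$ so small that the $r_j$-neighbourhood of this set also lies in $O_j$.

Let $(\gamma_j)$ be independent standard real Gaussians. The law of $\sum\gamma_j\zeta_j$ is centred, Gaussian and of full support. Almost surely, $2^{-j}\le|\gamma_j|\le2^j$ for all large $j$, by the Borel--Cantelli lemma. Then $\sum_{i>j}|\gamma_i|\,\|\zeta_i\|_{\HH^s}<r_j$ for large $j$, so that $\sum\gamma_i\zeta_i\in O_j$ for all large even $j$. Diagonalizing the covariance operator writes this measure as a randomization along a Hilbert basis.
\end{proof}

\subsection{Unbounded solutions: case 2, above the energy}

Now $0<\eta\le1$ and $1<s<1+\frac\eta{10}$. The added wave has less energy than the solution to which it is added, and the previous argument fails. We let $g$ increase at an amplitude which only the added wave reaches.

We first recall the subcritical theory. For $g\in\mathcal G_\eta$, the function $F(u)=g(u)u^3$ satisfies $uF(u)\ge0$ and $|F'(u)|\lesssim u^2+|u|^3$, uniformly in $g$. So \eqref{nlwg} is globally well-posed in $\HH^1$. The $\HH^1$ norm of the solution, and its norms \eqref{S1} on intervals of length $2\pi$, are bounded in terms of $\|\vec u(0)\|_{\HH^1}$ only. The solution depends continuously on $(g,\vec u(0))\in\mathcal G_\eta\times\HH^1$; for the dependence on $g$ one uses dominated convergence in $L^1L^2$. Finally, $u\in L^3_{loc}L^{18}$ gives $F(u)\in L^1_{loc}W^{1,3/2}\subset L^1_{loc}H^{1/2}$. Hence data in $\HH^s$ give $\vec u\in C(\R,\HH^s)$.

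\begin{proposition}\label{addg}
Let $g_0\in\mathcal G_\eta$ be constant outside a compact set, let $v_0$ be a smooth datum, and let $\delta,K>0$. There are $g\in\mathcal G_\eta$ arbitrarily close to $g_0$ and a smooth $\zeta$ with $\|\zeta\|_{\HH^s}\le\delta$, such that the solution of \eqref{nlwg} with data $v_0+\zeta$ satisfies $\|\vec u(T)\|_{\HH^s}>K$ for some $T>0$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{bubble} with $2K/\delta$ in place of $K$. The constants below do not depend on $\Lambda$.

\emph{Step 1: parameters.} Let $\chi$ be smooth, even, nondecreasing on $\R_+$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $\vartheta>0$ and $c=(\sup u\chi'(u))^{-1}$, set
$$a=\Lambda^{3/2-s-\vartheta},\qquad\gamma=ca^\eta,\qquad\mu=\delta\Lambda^{1/2-s},\qquad\eps=\mu\sqrt\gamma,$$
$$g(u)=g_0(u)+\gamma\,\chi(u/a).$$
Then $g\in\mathcal G_\eta$ for large $\Lambda$, and $g\to g_0$ in $C^\infty(\R)$.

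The time $T_\eps$ is comparable to $\eps^{-2}$, hence to $\Lambda^{2s-1}a^{-\eta}$. Our assumptions on $s$ and $\eta$ give
$$0<2s-1-\eta\big(\tfrac32-s\big)<3-2s<2-s .$$
So we can fix $\vartheta$ small and $\varrho$ large such that
\begin{equation}\label{param}
\eps\to0,\qquad T_\eps^{1/2+6/\varrho}=o(a),\qquad T_\eps=o(\Lambda^{2-s-6/\varrho}).
\end{equation}

Let $w$ be $\gamma^{-1/2}$ times the solution given by Proposition \ref{bubble}. It solves $(\partial_T^2+A^2)w+\gamma w^3=0$ with data $\zeta=\mu D_\Lambda\phi$, and $|w|\lesssim\mu J$. By Lemma \ref{Jbound}, its $L^4$ norm on each period is $O(\mu)$. Since $\gamma\mu^2T_\eps\lesssim1$, Lemma \ref{dil} and \eqref{S3} give $\|\vec w\|_{\HH^{1/2}}\lesssim\mu$ on $[0,T_\eps]$.

Let $u$ be the solution of \eqref{nlwg} with data $v_0+\zeta$. It is bounded in $\HH^1$. Write $u=v+w+r$, where
\begin{align*}
(\partial_T^2+A^2)v&=-g_0(u)u^3,&\vec v(0)&=v_0,\\
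(\partial_T^2+A^2)r&=-\gamma\big(\chi(u/a)u^3-w^3\big),&\vec r(0)&=0 .
\end{align*}
Let $T'\le T_\eps$ be maximal such that $\|\vec r\|_{\HH^{1/2}}\le\mu$ on $[0,T']$.

\emph{Step 2: $v$ stays below the threshold $a$.} We have $|\nabla(g_0(u)u^3)|\lesssim u^2|\nabla u|$, and $u$ is bounded in $L^2L^\varrho$ on each period. So $g_0(u)u^3$ is bounded in $L^1W^{1,q}\subset L^1H^{1-6/\varrho}$ on each period, where $\frac1q=\frac12+\frac2\varrho$. Hence
\begin{equation}\label{vhigh}
\|\vec v\|_{\HH^{2-6/\varrho}}\lesssim T_\eps\quad\text{on }[0,T_\eps].
\end{equation}
On $[0,T']$, the identity $v=u-w-r$ gives $\|1_{A\le T_\eps}v\|_{H^1}\lesssim1+T_\eps^{1/2}\mu\lesssim1$. We apply Bernstein's inequality to this part of $v$, and to the remaining part together with \eqref{vhigh}. This gives $\|v\|_{L^\infty}\lesssim T_\eps^{1/2+6/\varrho}$. By \eqref{param}, $|v|\le a/2$ on $[0,T']$ for large $\Lambda$.

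\emph{Step 3: $r$ is negligible.} Let $\Xi(u)=\chi(u/a)u^3$. If $|v|\le a/2$, then for every real $y$,
$$|\Xi'(y+v)|\lesssim y^2,\qquad|\Xi(y+v)-y^3|\lesssim a^{1/2}|y|^{5/2}.$$
Indeed, $\Xi(y+v)$ and $\Xi'(y+v)$ vanish if $|y|\le a/2$. If $|y|>a/2$, then $|y+v|\le2|y|$ and $|\Xi(y+v)-y^3|\lesssim ay^2$. On $[0,T']$ we thus have
$$|\Xi(u)-w^3|\lesssim(w^2+r^2)|r|+a^{1/2}|w|^{5/2}.$$

Let $I=[T_0,T_1]\subset[0,T']$ have length at most $2\pi$, and let $\Sigma=\|r\|_{L^4(I\times S^3)}$. By Lemma \ref{Jbound} and $a/(\mu\Lambda)=\Lambda^{-\vartheta}/\delta$,
$$\gamma\|\Xi(u)-w^3\|_{L^{4/3}(I\times S^3)}\lesssim\eps^2\Sigma+\gamma\Sigma^3+\eps^2\mu\Lambda^{-\vartheta/2}.$$
Recall that $\gamma\mu^2=\eps^2$ is small. By \eqref{S2} and continuity in $T_1$, we get $\Sigma\lesssim\|\vec r(T_0)\|_{\HH^{1/2}}+\mu\Lambda^{-\vartheta/2}\lesssim\mu$. Then \eqref{S3} gives
$$\|\vec r(T_1)\|_{\HH^{1/2}}\le(1+C\eps^2)\|\vec r(T_0)\|_{\HH^{1/2}}+C\eps^2\mu\Lambda^{-\vartheta/2}.$$
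Iterating over $O(\eps^{-2})$ periods, we obtain $\|\vec r\|_{\HH^{1/2}}\lesssim\mu\Lambda^{-\vartheta/2}$ on $[0,T']$. Hence $T'=T_\eps$ for large $\Lambda$.

\emph{Step 4: conclusion.} We have shown that $\vec r(T_\eps)$ is $o(\mu)$ in $\HH^{1/2}$. By \eqref{vhigh} and \eqref{param}, $\vec v(T_\eps)$ is $o(\mu\Lambda^{s'-1/2})$ in $\HH^{s'}$ for $s'=2-6/\varrho$. So Proposition \ref{bubble}(ii) applies with $\xi=\sqrt\gamma\,(\vec v+\vec r)(T_\eps)$. It gives $\|\vec u(T_\eps)\|_{\HH^s}\ge2K-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Consider the set of $(g,\vec u(0))\in\mathcal G_\eta\times\HH^s$ such that $\sup_{T>0}\|\vec u(T)\|_{\HH^s}>k$. It is open, because the solution depends continuously on $(g,\vec u(0))$ in $\HH^1$, and the $\HH^s$ norm is lower semicontinuous on $\HH^1$. The functions that are constant outside a compact set are dense in $\mathcal G_\eta$, as one sees by truncating $g'$. So this set is dense by Proposition \ref{addg}. The intersection over $k$ is residual, and \eqref{unb} holds on it. The Kuratowski--Ulam theorem concludes the proof.
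\end{proof}

\appendix
\section{Appendix: computations in the basis of monomials}

\begin{proof}[Proof of Lemma \ref{prod}]
Let $g=\sum b_{n,m}e_{n,m}$ and $h=\sum b'_{n,m}e_{n,m}$. The coefficient of $z_1^jz_2^k$ in $gh$ is
$$c_{j,k}=\sum_{n+n'=j,\ m+m'=k}b_{n,m}b'_{n',m'}\binom{n+m}n^{1/2}\binom{n'+m'}{n'}^{1/2}.$$
For fixed $m,m'$ we have $\sum_{n+n'=j}\binom{n+m}n\binom{n'+m'}{n'}=\binom{j+k+1}j$. Let $N_k$ be the number of values of $m$ that can occur in $c_{j,k}$. The Cauchy--Schwarz inequality and \eqref{mono} give
$$|c_{j,k}|^2\,\|z_1^jz_2^k\|_{L^2}^2\le\frac{N_k}{k+1}\sum_{n+n'=j,\ m+m'=k}|b_{n,m}|^2|b'_{n',m'}|^2 .$$
In general $N_k\le k+1$. If $g,h\in\DD_N$ and $g_0=0$, then $N_k\le k/N$. We multiply by $(j+k+1)^{\pm2\alpha}$ and sum, using
$$n'+m'+1\le j+k+1\le(n+m+1)+(n'+m'+1).$$
This proves the inequalities.

For $g=h=\sum b_nz_1^n$ and $\alpha=0$, equality holds if and only if $b_nb_{j-n}$ is independent of $n$ for every $j$. If $b_0=0$, this forces $b_n^2=b_0b_{2n}=0$ for all $n$. Otherwise it means that $(b_n)$ is a geometric sequence.
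\end{proof}

\begin{proof}[Proof of Lemma \ref{mom}]
(i) The operators $X_j$ preserve the degree in $z_2$, and $M_1+iM_2=2\langle K_+f,f\rangle$. We sum the inequality
$$2\sqrt{(n+1)(n+m+1)}\,|b_{n,m}b_{n+1,m}|\le(n+m+1)|b_{n,m}|^2+(n+1)|b_{n+1,m}|^2$$
to get $M(f)\in\mathcal C$. The value of $M(k_p)$ follows by summing power series.

(ii) We have $2fK_+f=z_1(A+1)(f^2)$, $2fK_-f=\partial_{z_1}(f^2)$ and $2fX_0f=(X_0+1)(f^2)$. By \eqref{mono}, the operators $z_1(A+1)$ and $\partial_{z_1}$ are adjoint to each other for the $L^2$ product of holomorphic functions. So $2fX_jf=\tilde X_j(f^2)$ with $\tilde X_j$ symmetric in $L^2$, and $(f^2,fX_jf)$ is real. Finally, $\partial_\tau M(f)=2\Im(f^2,fXf)$ along \eqref{res}.

(iii) By \eqref{mono},
$$\int\frac{|e_{n,m}|^2}{|z_2|^2}\,d\sigma=\frac1m,\qquad\int\frac{(1+|z_1|^2)|e_{n,m}|^2}{|z_2|^4}\,d\sigma=\frac{2n+m+1}{m(m-1)},$$
$$\int\frac{z_1e_{n,m}\overline{e_{n+1,m}}}{|z_2|^4}\,d\sigma=\frac{\sqrt{(n+1)(n+m+1)}}{m(m-1)} .$$
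The other matrix elements vanish by invariance under the rotations of $z_1$.

(iv) We have
$$Xk_p(\zeta)=\frac{k_p(\zeta)}{1-\bar p\zeta}\,V,\qquad V=\big(1+\bar p\zeta,\ \zeta+\bar p,\ i(\bar p-\zeta)\big).$$
Put $\Delta=(1-|p|^2)(1-|\zeta|^2)$. Expanding both sides, one checks that
$$\Im\big((1-p\bar\zeta)V\big)=\frac\Delta2\,\bn(p)\wedge\bn(\zeta),\qquad1+[\bn(p),\bn(\zeta)]=\frac{2|1-\bar p\zeta|^2}{\Delta}.$$
Therefore
$$4(1-|\zeta|^2)\Im\big(k_p\overline{Xk_p}\big)=-\frac{2\Delta^2}{|1-\bar p\zeta|^4}\,\bn(p)\wedge\bn(\zeta)=-\Phi(\bn(p),\bn(\zeta)).\qedhere$$
\end{proof}

\end{document}
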